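\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label={\normalfont(\roman*)},nosep}

\title{Curvature blow-up of embedded minimal discs\\ beyond $C^{1,1}$ curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct properly embedded minimal discs in a Euclidean ball whose curvatures blow up exactly on a convergent sequence of points lying on no $C^{1,1}$ curve. This answers a question of White in the negative. We also show that, locally, every closed subset of a $C^{1,1}$ curve is a blow-up set. In both cases the discs are slices of helicoidal sweepouts of a cylinder, mapped to $\R^3$ in such a way that every slice is minimal.
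\end{abstract}

\section{Introduction}

Given a sequence of minimal discs $D_n$, properly embedded in an open set $U\subset\R^3$, where can their curvatures become unbounded? We call $K\subset U$ the \emph{blow-up set} of the sequence if the second fundamental forms $A_{D_n}$ are uniformly bounded on compact subsets of $U\setminus K$ and every point of $K$ is a limit of points $x_n\in D_n$ with $|A_{D_n}|(x_n)\to\infty$. Every sequence has a subsequence with a blow-up set. The model case is a sequence of shrinking helicoids, for which $K$ is the axis. By the work of Colding and Minicozzi \cite{CM4}, the discs always resemble double spiral staircases near $K$, and $K$ is locally contained in a Lipschitz curve.

Meeks \cite{Meeks} proved that if the discs converge to a foliation away from a curve $K$, then $K$ is of class $C^{1,1}$ and orthogonal to the leaves. Meeks and Weber \cite{MW} showed that every $C^{1,1}$ curve occurs in this way. The blow-up set need not be a whole curve, however. It can be a point \cite{CMproper}, a finite subset of a line \cite{Dean}, a segment \cite{Khan}, and indeed any closed subset of a line, as shown by Hoffman and White \cite{HW} and by Kleene \cite{Kleene}. The best general regularity result is due to White \cite{White}: the blow-up set is always contained in a $C^1$ curve. He asked whether $C^1$ can be replaced by $C^{1,1}$ and, if so, whether every closed subset of a $C^{1,1}$ curve is a blow-up set. To our knowledge both questions have remained open.

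Throughout, curves are embedded one-dimensional submanifolds, and $B\subset\R^3$ denotes the open ball of radius $\frac14$ around the origin. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a sequence of properly embedded minimal discs in $B$ whose blow-up set $K$ has the following properties.
\begin{enumerate}
\item $K$ consists of a sequence of points $p_k$ and its limit $p_\infty\in B$.
\item Any $C^1$ curve containing $K$ is, near $p_\infty$, the graph of a function $f$ over the $x_3$-axis, and the modulus of continuity $\varpi$ of $f'$ satisfies
\[
\limsup_{r\to0}\frac{\varpi(r)}{r\log\log(1/r)}>0 .
\]
\item In particular, $K$ is not contained in any $C^{1,1}$ curve.
\end{enumerate}
\end{theorem}

For comparison, the blow-up sets in all the examples above lie on $C^{1,1}$ curves. The next theorem gives a local answer to the second question. It shows that the two known families of examples, whole $C^{1,1}$ curves and closed subsets of lines, have a common generalisation.

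\begin{theorem}\label{thm:second}
Let $\Gamma\subset\R^3$ be a $C^{1,1}$ curve and $p\in\Gamma$. There is an open ball $U$ around $p$ such that every relatively closed subset of $\Gamma\cap U$ is the blow-up set of a sequence of properly embedded minimal discs in $U$.
\end{theorem}

Our construction resembles one of Schulz \cite{Schulz}. To find minimal M\"obius bands in a solid torus, he lays out a one-parameter family of helicoids in a straight cylinder, maps the cylinder to the torus, and extracts one minimal surface by min-max methods. We also transplant a family of helicoids, but we choose the map so that \emph{every} member becomes minimal, and no min-max argument is needed. The formula for a single member is of Bj\"orling type, as in \cite{MW}. Holomorphic data with variable pitch were used in \cite{CMproper,Dean,Khan,Kleene}, and foliations by rotated copies of a disc appear in \cite{HW}.

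The map is constructed in Section~\ref{sec:sweepout}. In Section~\ref{sec:embedded} we prove that it is injective where it matters, so that all slices are embedded at once. Our criterion allows the axis to have very large curvature, provided that it spirals in the appropriate sense. In Section~\ref{sec:displacement} we use this freedom to shift the axis sideways by about $d^2\log\log(1/d)$ while it climbs a height $d$. Both theorems are proved in Section~\ref{sec:proof}.

\section{Construction of helicoidal sweepouts}\label{sec:sweepout}

We identify $\R^3$ with $\C\times\R$ and write $\xi=u+iv$ for a complex variable. For a holomorphic function $f$ we set $f^*(\xi)=\overline{f(\bar\xi)}$. When $u\in\R$ is fixed, we abbreviate $f_t=f(u+it)$. The letters $c,C$ denote positive absolute constants. The number $\eta\in(0,\frac1{100})$ is a small absolute constant, to be fixed in Section~\ref{sec:embedded}; the constants $c,C$ do not depend on it.

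\paragraph{Pitch and tilt.}
A sweepout is determined by two holomorphic functions. The function $h$ prescribes the pitch of the helicoids and $\beta$ prescribes the direction of their axis.

\begin{definition}
Let $b\colon\R\to(0,\infty)$ be continuous and $S=\{u+iv:|v|\le b(u)\}$. A pair $(h,\beta)$ of functions holomorphic near $S$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[label=(A\arabic*)]
\item $h$ is real on $\R$ with $\inf_\R h>0$. On $S$ we have $\Re h>0$, $|h|\le\eta$ and $|h'|\le\eta\Re h$.
\item $|h(u+ib(u))|\,e^{b(u)}=1$ for all $u\in\R$.
\item $|\beta|\le\eta$ on $\R$, and for all $u\in\R$ and $|s|\le v\le b(u)$,
\[
|h_v|\,|\beta'_s|\,e^{(v+s)/2}\le\eta\Re h_v .
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:basic}
Let $(h,\beta)$ be admissible, let $|t|\le v\le b(u)$ and set $\lambda=\Re h_v/|h_v|\in(0,1]$. Then
\begin{enumerate}
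\item $\Re h_t\ge e^{-\eta(v-t)}\Re h_v$, \ $|h_t-h_v|\le(e^{\eta(v-t)}-1)|h_v|$ \ and \ $|h_t|\le e^{-t}$;
\item $|\beta_t-\beta_v|\le2\eta\lambda e^{-(v+t)/2}\le2\eta\lambda$ \ and \ $|\beta_t|\le5\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A1), the logarithmic derivatives of $\Re h_t$ and $h_t$ with respect to $t$ are bounded by $\eta$. This gives the first two inequalities. It also shows that $|h_t|e^t$ is increasing, so the third follows from (A2). For (ii), integrate (A3) over $s\in[t,v]$ and compare $\beta_t$ with $\beta_0$.
\end{proof}

\paragraph{Minimal helicoids.}
For $(P,Q)\in\C^2$ let
\begin{align*}
\Phi(P,Q)&=\bigl(Q^2-P^2,\,-i(P^2+Q^2),\,2PQ\bigr),\\
\mathbf n(P,Q)&=\bigl(2\Re(\bar PQ),\,2\Im(\bar PQ),\,|P|^2-|Q|^2\bigr).
\end{align*}
With respect to the complex bilinear dot product, $\Phi\cdot\Phi=0$ and $\mathbf n\cdot\Phi=0$. More generally, expanding both sides shows that
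\begin{equation}\label{eq:identity}
\mathbf n(P,Q)\cdot\Phi(1,q)=2(Pq-Q)(\bar P+q\bar Q)\qquad\text{for all }q\in\C.
\end{equation}
Given an admissible pair, we set
\[
T=\bigl(\beta+\beta^*,\,-i(\beta-\beta^*),\,1-\beta\beta^*\bigr),\qquad N=\Phi(1,\beta).
\]
Let $\gamma$ be a primitive of $hT$ which is real on $\R$. We call $\gamma|_\R$ the \emph{axis}. It satisfies
\begin{equation}\label{eq:axis}
\gamma'=h\,\bigl(2\beta,\,1-|\beta|^2\bigr)\in\C\times\R\qquad\text{on }\R.
\end{equation}
We always choose the constant of integration so that the axis passes within distance $\eta$ of the origin. For $\tau\in\R$ and $\omega=e^{i(\xi+\tau)}$ we define $X^\tau\colon S\to\R^3$ by
\[
X^\tau=\gamma(0)+\Re\int_0^\xi\frac{h}{2\omega}\,\Phi(1-\beta^*\omega,\ \beta+\omega)\,d\xi .
\]
The two arguments of $\Phi$ have no common zero because $1+\beta\beta^*\ne0$. Hence $X^\tau$ is a conformal minimal immersion with normal vector $\mathbf n(1-\beta^*\omega,\beta+\omega)$.

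The solid cylinder $Z=\{(u,w)\in\R\times\C:|w|\le b(u)\}$ is swept out by the helicoids $(u,v)\mapsto(u,ve^{i(u+\tau)})$. A single map takes all of them to our minimal surfaces.

\begin{lemma}[Sweepout construction]\label{lem:sweepout}
Let $J(u,v)=\frac12\int_{-v}^ve^th_tN_t\,dt$. The formula
\begin{equation}\label{eq:Psi}
\Psi(u,w)=\Re\gamma(u+i|w|)+\Re\Bigl(i\bar w\,\frac{J(u,|w|)}{|w|}\Bigr)
\end{equation}
defines a real analytic map $\Psi\colon Z\to\R^3$ with $\Psi(u,0)=\gamma(u)$ and
\[
X^\tau(u+iv)=\Psi\bigl(u,ve^{i(u+\tau)}\bigr).
\]
The differential of $\Psi$ is invertible along $\{w=0\}$.
\end{lemma}

\begin{proof}
The integrand defining $X^\tau$ equals $hT+\frac h2(\omega^{-1}N-\omega N^*)$. The second summand is purely imaginary on $\R$, so $X^\tau=\gamma$ there. Let $\sigma=e^{i(u+\tau)}$. Integration from $u$ to $u+iv$ gives
\[
X^\tau(u+iv)=\Re\gamma(u+iv)+\Re\Bigl(\frac{i\bar\sigma}2\int_0^ve^th_tN_t\,dt-\frac{i\sigma}2\int_0^ve^{-t}h_tN^*_t\,dt\Bigr).
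\]
Replacing the last term by its complex conjugate and $t$ by $-t$, we obtain
\begin{equation}\label{eq:X}
X^\tau(u+iv)=\Re\gamma(u+iv)+\Re\bigl(i\bar\sigma J(u,v)\bigr).
\end{equation}
Both $\Re\gamma(u+iv)$ and $J(u,v)/v$ are even, real analytic functions of $v$. Thus $\Psi$ is real analytic and has the stated relation to $X^\tau$. At $w=0$ we have $d\Psi=hT\,du+h\Re(iN\,d\bar w)$. On $\R$ the nonzero vectors $T=\mathbf n(1,\beta)$, $\Re N$ and $\Im N$ are pairwise orthogonal, so $d\Psi$ is invertible.
\end{proof}

\section{Embeddedness estimate}\label{sec:embedded}

\begin{lemma}[Transversality]\label{lem:jacobi}
If $\eta$ is sufficiently small, then $\partial_\tau X^\tau$ is transverse to $X^\tau$ wherever $v\neq0$. Consequently $d\Psi$ is invertible everywhere.
\end{lemma}

\begin{proof}
Since $X^\tau(u-iv)=X^{\tau+\pi}(u+iv)$, we may assume $v>0$. By \eqref{eq:X} we have $\partial_\tau X^\tau=\Re(\bar\sigma J)$. At $u+iv$ the normal vector is $\mathbf n(P,Q)$ with
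\[
P=1-\overline{\beta_{-v}}\,\sigma e^{-v},\qquad Q=\beta_v+\sigma e^{-v}.
\]
By \eqref{eq:identity}, the function $\Lambda=-\mathbf n(P,Q)\cdot\partial_\tau X^\tau$ is therefore given by
\[
\Lambda=\Re\int_{-v}^ve^{t-v}\,h_t\,a_1(t)\,a_2(t)\,dt,
\]
where
\begin{align*}
a_1(t)&=-\bar\sigma e^v(P\beta_t-Q)=1+\beta_t\overline{\beta_{-v}}-\bar\sigma e^v(\beta_t-\beta_v),\\
a_2(t)&=\bar P+\beta_t\bar Q=1+\beta_t\overline{\beta_v}+\bar\sigma e^{-v}(\beta_t-\beta_{-v}).
\end{align*}
Let $a=1+|\beta_v|^2\ge1$. Lemma~\ref{lem:basic}\,(ii) gives
\[
|a_1(t)-a|\le C\eta\lambda e^{(v-t)/2},\qquad|a_2(t)-a|\le C\eta\lambda,
\]
and hence $|a_1a_2-a^2|\le C\eta\lambda e^{(v-t)/2}$. We substitute $r=v-t$ and use Lemma~\ref{lem:basic}\,(i) together with $\lambda|h_v|=\Re h_v$. This yields
\[
\Lambda\ge\Re h_v\int_0^{2v}\bigl(e^{-(1+\eta)r}-C\eta e^{-(\frac12-\eta)r}\bigr)\,dr
\ge(c-C\eta)\min\{v,1\}\Re h_v ,
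\]
which is positive for small $\eta$. The last assertion follows from Lemma~\ref{lem:sweepout}.
\end{proof}

\begin{lemma}[Properness]\label{lem:proper}
If $\eta$ is sufficiently small, then $\Psi^{-1}(\overline B)$ is compact and disjoint from $\partial Z$.
\end{lemma}

\begin{proof}
For $0\le v\le b(u)$, Lemma~\ref{lem:basic} gives
\[
|\Re\gamma(u+iv)-\gamma(u)|\le C\int_0^\infty\min\{\eta,e^{-t}\}\,dt\le C\sqrt\eta,
\qquad|J(u,v)|\le C.
\]
Since $\inf_\R h>0$, the height $x_3(\gamma(u))$ tends to $\pm\infty$ as $u\to\pm\infty$. Thus $\Psi^{-1}(\overline B)$ is compact.

Now let $v=b(u)$, so that $|h_v|e^v=1$ and $e^{-v}\le\eta$. With $N^0=(-1,-i,0)$ we have $|N_t-N^0|\le C\eta$. By Lemma~\ref{lem:basic}\,(i),
\[
\bigl|J-\tfrac12h_ve^vN^0\bigr|\le C\int_0^\infty e^{-r}\bigl(e^{\eta r}-1+\eta e^{\eta r}\bigr)\,dr+Ce^{-2v}\le C\eta.
\]
Hence, on $\partial Z$, the vector $\Psi(u,w)-\gamma(u)$ lies within $C\sqrt\eta$ of a horizontal vector of length $\frac12$. By \eqref{eq:axis}, the horizontal part of $\gamma(u)$ has length at most $C\eta(1+|x_3(\gamma(u))|)$. If $|x_3(\gamma(u))|\le1$, the horizontal part of $\Psi(u,w)$ is therefore longer than $\frac14$. Otherwise its vertical part is.
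\end{proof}

We now fix $\eta$. By \eqref{eq:axis} we may also assume that the axis meets $B$ in a single arc.

\begin{corollary}[Embedded discs]\label{cor:disc}
Let $Z^\circ$ be the component of $\Psi^{-1}(B)$ containing this arc. Then $\Psi\colon Z^\circ\to B$ is a diffeomorphism. If $\Delta\subset S$ is the component of $(X^0)^{-1}(B)$ containing the arc, then $D=X^0(\Delta)$ is a properly embedded minimal disc in $B$.
\end{corollary}

\begin{proof}
By Lemmata~\ref{lem:jacobi} and~\ref{lem:proper}, the map $\Psi\colon Z^\circ\to B$ is a proper local diffeomorphism, hence a covering. As $B$ is simply connected, it is a diffeomorphism. The embedding $u+iv\mapsto(u,ve^{iu})$ identifies $\Delta$ with a closed subset of $Z^\circ$, so $D$ is properly embedded. Finally, $\Delta$ is relatively compact in the simply connected interior of $S$ and $|X^0|^2$ is subharmonic. By the maximum principle, $\Delta$ is simply connected.
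\end{proof}

\begin{lemma}[Location of the blow-up]\label{lem:blowup}
Let $(h^n,\beta^n)$ be admissible pairs with axes $\gamma^n$ and discs $D_n$, and let $x\in B$.
\begin{enumerate}
\item If the axes stay at a positive distance from $x$, then $|A_{D_n}|$ is uniformly bounded near $x$.
\item Suppose that $\gamma^n(u_n)\to x$ and that $h^n(u_n+\cdot)$ and $\beta^n(u_n+\cdot)$ converge uniformly near $0\in\C$, the former to a function which is positive at $0$. Then $|A_{D_n}|$ is uniformly bounded near $x$.
\item If $\gamma^n(u_n)\to x$ and $h^n(u_n)\to0$, then $|A_{D_n}|(\gamma^n(u_n))\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:jacobi}, the normal part of $\partial_\tau X^\tau$ is a Jacobi field without zeros on the complement of the axis in $D_n$. This complement is therefore stable \cite{FCS}. Schoen's estimate \cite{Schoen} states that a two-sided stable minimal surface in $\R^3$ satisfies $|A|\le C/r$ at distance $r$ from its boundary, and the claim follows.

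(ii) By \eqref{eq:Psi}, the maps $\Psi^n(u_n+\cdot,\cdot)$ converge smoothly near $(0,0)$ to a map with invertible differential. So a fixed small neighbourhood of $(0,0)$ is mapped onto a set containing a fixed neighbourhood of $x$. Since $\Psi^n$ is injective on $Z^\circ$, no other part of $D_n$ comes near $x$. The part in question is the image of a piece of a standard helicoid under uniformly controlled diffeomorphisms.

(iii) Along the axis, the Gauss map in stereographic projection is $g=(\beta+\omega)/(1-\bar\beta\omega)$ with $|\omega|=1$. Taking $v=s=0$ in (A3) gives $|\beta'|\le\eta$. Hence the unit normal turns with speed $2|g'|/(1+|g|^2)\ge1-C\eta$, which is at least $\frac12$ if $\eta$ was chosen small enough. As $|\gamma'|\le2h$, we get $|A|\ge1/(4h)$.
\end{proof}

\section{Displacement estimate}\label{sec:displacement}

\paragraph{Pitch profiles.}
Let $M_0$ be a large absolute constant. Suppose that
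\begin{equation}\label{eq:parameters}
d>0,\qquad M\ge M_0,\qquad M^{3/4}\le R\le M/2,\qquad de^{M-R}\ge M^2 .
\end{equation}
The \emph{profile} with parameters $(d,M,R)$ and its domain are
\begin{gather*}
H(\xi)=\frac{dM}{\pi(M^2+\xi^2)}=\frac d{2\pi}\Bigl(\frac1{M+i\xi}+\frac1{M-i\xi}\Bigr),\\
G=\bigl\{x+iv:|v|\le\max\{M-R,|x|/2\}\bigr\}.
\end{gather*}
Note that $\int_\R H=d$.

\begin{lemma}\label{lem:profile}
If $M_0$ is sufficiently large, the following statements hold for $x+iv\in G$.
\begin{enumerate}
\item $|H|\le d/R$, \ $|H|\le2\sqrt{M/R}\,\Re H$ \ and \ $|H'|\le4M^{-5/8}\Re H$.
\item If $m=M-|v|\ge R$, then $\Re H\ge\frac d{2\pi}\frac m{m^2+x^2}$. If $|x|\ge4M$, then $\Re H\ge\frac{dM}{10x^2}$.
\item $e^{|v|}\Re H\ge4$ on $\partial G$ and on $\{|v|=M-R,\ |x|\le4M\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The poles $\pm iM$ have distance at least $R$ from $G$, so $|H|\le d/R$ and $|H'|\le2|H|/R$. We have $M^2+\xi^2=(M^2-v^2+x^2)+2ixv$, and the real part is positive on $G$. The ratio of imaginary to real part is at most $2|x|M/(MR+x^2)\le\sqrt{M/R}$ in modulus if $|v|\le M-R$. It is at most $\frac43$ if $|x|\ge2|v|$. This proves (i) and shows that
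\begin{equation}\label{eq:far}
\Re H\ge\frac35|H|\ge\frac{3dM}{5\pi(M^2+\frac54x^2)}\qquad\text{if }|x|\ge2|v|.
\end{equation}
For $|v|\le M-R$, both partial fractions of $H$ have positive real part. One of them gives the first claim in (ii), and \eqref{eq:far} gives the second. The other partial fraction gives $\Re H\ge cd/M$ if in addition $|x|\le4M$. On the remaining part of $\partial G$ we have $|x|=2|v|$ and $|v|\ge M-R\ge M/2$, so $\Re H\ge cdM/v^2$ by \eqref{eq:far}. In both cases $e^{|v|}\Re H\ge cde^{M-R}/M\ge cM$, which proves (iii).
\end{proof}

\begin{corollary}[Chains of profiles]\label{cor:chain}
Let finitely many profiles $H^j$ with domains $G^j$, indexed by consecutive integers, satisfy $\sum_jd_j/R_j\le\eta/4$. For large $\ell$ let
\[
\mathcal H(\xi)=\ell^{-2}+\sum_jH^j(\xi-j\ell),\qquad\mathcal G=\bigcap_j(G^j+j\ell).
\]
If $M_0$ is sufficiently large, then $\Re\mathcal H>0$, $|\mathcal H|\le\eta/2$ and $|\mathcal H'|\le\frac\eta{10}\Re\mathcal H$ on $\mathcal G$. Moreover, if $h$ satisfies {\normalfont(A1)} on $\mathcal G$ and $|h|\ge\frac12|\mathcal H|$, then {\normalfont(A2)} holds for a unique continuous function $b$ with $S\subset\mathcal G$.
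\end{corollary}

\begin{proof}
The inequalities follow by summing Lemma~\ref{lem:profile}\,(i). The function $|h_v|e^v$ has positive derivative in $v$ and is smaller than $1$ at $v=0$. All summands of $\mathcal H$ have positive real part on $\mathcal G$, so by Lemma~\ref{lem:profile}\,(iii) it is at least $2$ on the upper boundary of $\mathcal G$.
\end{proof}

\paragraph{Bending a profile.}
We now specialise to
\begin{equation}\label{eq:thin}
R=M^{3/4},\qquad d=e^{2R-M},
\end{equation}
which satisfies \eqref{eq:parameters} for large $M$. Let $E(z)=\pi^{-1/2}\int_{-\infty}^ze^{-s^2}ds$ and
\[
\Theta(\xi)=d\,E\Bigl(\frac{\xi-iM}R\Bigr).
\]
Along horizontal lines $\Theta$ tends to $0$ on the left and to $d$ on the right. For real $y$ and $\mu>0$ we have $|E(y-i\mu)|\le1+\mu e^{\mu^2}$. Taking $\mu=M/R=M^{1/4}$, we find for large $M$ that
\begin{equation}\label{eq:Thetasmall}
|\Theta|\le e^{-M/2}\qquad\text{on }\R.
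\end{equation}

\begin{lemma}\label{lem:bend}
Let $x+iv\in G$, $|s|\le v$ and $0\le\rho\le1$. Suppose that either $|x|\ge4M$, or else $v\le M-R$ and $\rho\le de^v$. Then
\[
\rho\,e^{(s-v)/2}\,|\Theta'(x+is)|\le C\Re H(x+iv).
\]
\end{lemma}

\begin{proof}
We have $|\Theta'(x+is)|\le\frac dR\exp\bigl(((M-s)^2-x^2)/R^2\bigr)$. If $|x|\ge4M$, then $v\le|x|/2$ and $|M-s|\le\frac34|x|$. Hence
\[
|\Theta'(x+is)|\le\frac dRe^{-7x^2/(16R^2)}\le\frac{CdR}{x^2},
\]
and Lemma~\ref{lem:profile}\,(ii) applies.

In the second case let $m=M-v\in[R,M]$ and $r=v-s\in[0,2M]$. Then $(M-s)^2\le2m^2+2r^2$ and $\rho\le\min\{1,e^{2R-m}\}$. Since $R^2=M^{3/2}$, we have $2r^2/R^2\le r/2$ and $2m^2/R^2\le m/4$ for large $M$. The left-hand side of the claim is thus at most
\[
\frac dR\,\min\{1,e^{2R-m}\}\,e^{2m^2/R^2}\,e^{-x^2/R^2}.
\]
The product of the two middle factors is at most $e^{32}$ if $m\le4R$, and at most $e^{-m/4}$ if $m\ge4R$. In both cases we obtain the upper bound
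\[
\frac{Cd}m\,e^{-x^2/m^2}\le\frac{Cdm}{m^2+x^2},
\]
and Lemma~\ref{lem:profile}\,(ii) applies again.
\end{proof}

By \eqref{eq:axis}, the sideways displacement of the axis is measured by $\int_\R h\beta$. The following computation is the source of the double logarithm.

\begin{lemma}[Displacement estimate]\label{lem:displacement}
With parameters as in \eqref{eq:thin},
\[
-\Im\int_\R H\Theta\,dx\ \ge\ c\,d^2\log M .
\]
\end{lemma}

\begin{proof}
The Fourier representation of the Gaussian gives
\[
\Theta(x)=\frac d2+\frac d\pi\int_0^\infty\sin\bigl(y(x-iM)\bigr)\,e^{-R^2y^2/4}\,\frac{dy}y .
\]
Since $\int_\R H(x)e^{\pm iyx}dx=de^{-My}$ for $y>0$, we have
\[
\int_\R H(x)\sin\bigl(y(x-iM)\bigr)\,dx=-\frac{id}2\bigl(1-e^{-2My}\bigr).
\]
Fubini's theorem applies because $|\sin(y(x-iM))|\le e^{My}(y|x-iM|)^{1/2}$. Therefore
\[
-\Im\int_\R H\Theta\,dx=\frac{d^2}{2\pi}\int_0^\infty\bigl(1-e^{-2My}\bigr)e^{-R^2y^2/4}\,\frac{dy}y
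\ge c\,d^2\int_{1/M}^{1/R}\frac{dy}y=\frac c4\,d^2\log M.\qedhere
\]
\end{proof}

\begin{remark}
At unit distance from the axis, which corresponds to $v\approx M-2R$, the tilt $\Theta$ is a smoothed step of size $d$. This is all that embeddedness requires. On the axis itself $\Theta$ oscillates with a much larger amplitude. Its average against the Poisson kernel $H$ contains the Hilbert transform of the step, which is logarithmically large.
\end{remark}

\section{Control of the blow-up set}\label{sec:proof}

In both proofs we fix a finite chain of profiles and let the spacing $\ell$ tend to infinity. We refer to $[(j-\frac12)\ell,(j+\frac12)\ell]$ as the $j$-th \emph{period}. On it, the summands of $\mathcal H$ other than $H^j(\cdot-j\ell)$ tend to zero uniformly and in $L^1$. They also tend to zero uniformly on complex discs of any fixed radius around $j\ell$. At the endpoints of the periods, $\mathcal H$ itself tends to zero.

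\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa>0$ be a small constant and $k_0\ge M_0$ a large integer. For $k\ge k_0$ let $H^k$, $\Theta^k$ and $d_k$ be given by \eqref{eq:thin} with $M=k$. Given $n\ge k_0$, we form the chain consisting of $H^{k_0},\dots,H^n$ and two further profiles with parameters $(1,M_0,M_0/2)$ at the positions $k_0-1$ and $n+1$. Corollary~\ref{cor:chain} applies if $M_0$ and $k_0$ are large. We set
\[
h=\mathcal H,\qquad\beta(\xi)=\kappa\sum_{k=k_0}^n(-1)^k\,\Theta^k(\xi-k\ell).
\]

\emph{Admissibility.} Corollary~\ref{cor:chain} gives (A1) and (A2). By \eqref{eq:Thetasmall} we have $|\beta|\le\eta$ on $\R$. Let $|s|\le v\le b(u)$ and $\rho=|h_v|e^v\le1$. We check the hypothesis of Lemma~\ref{lem:bend} for each $k\in\{k_0,\dots,n\}$, with $x=u-k\ell$ and $M,R,d$ the parameters of $H^k$.

Suppose that $|x|<4M$. Then $v\le M-R$. Otherwise $u+i(M-R)$ would belong to $S$, where $|h|e^{\Im\xi}\le1$, contradicting Lemma~\ref{lem:profile}\,(iii). On the compact set $\{|x|\le4M,\ 0\le v\le M-R\}$ we have $|h|\le d/R+o(1)\le d$ once $\ell$ is large in terms of $n$. Hence $\rho\le de^v$, as required. Summing Lemma~\ref{lem:bend} over $k$, we obtain
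\[
|h_v|\,|\beta'_s|\,e^{(v+s)/2}=\rho\,e^{(s-v)/2}|\beta_s'|\le C\kappa\Re h_v .
\]
So (A3) holds if we fix $\kappa$ with $C\kappa\le\eta$.

\emph{The blow-up set.} Let $s_k=\kappa\sum_{j=k_0}^{k-1}(-1)^jd_j$, which is a \emph{real} number. As $\ell\to\infty$, the function $\beta(k\ell+\cdot)$ converges to
\[
\theta^k=s_k+(-1)^k\kappa\,\Theta^k,
\]
uniformly over the $k$-th period and on compact subsets of $\C$. By \eqref{eq:axis}, the piece of the axis over this period converges, up to translation, to an arc with velocity $H^k(2\theta^k,1-|\theta^k|^2)$. The chord of this arc is
\[
V_k=\int_\R H^k\,\bigl(2\theta^k,\,1-|\theta^k|^2\bigr)\,dx .
\]
The two additional profiles contribute almost vertical straight segments of length at least $1$.

We normalise $\gamma((k_0-\frac12)\ell)=0$ and choose $\ell=\ell_n$ so large that all the convergences just described hold up to an error $1/n^2$, on complex discs of radius $n$ where applicable. Let $D_n$ be the resulting discs and let
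\[
p_k=\sum_{j=k_0}^{k-1}V_j,\qquad p_\infty=\lim_{k\to\infty}p_k .
\]
These points lie in $B$ because $\sum_kd_k$ is small. In $B$ the axes converge to a curve made of these points, open arcs joining $p_k$ to $p_{k+1}$, and two straight segments issuing from $p_{k_0}$ and $p_\infty$. Lemma~\ref{lem:blowup}\,(i) applies off this curve and part (ii) applies on the open arcs and segments. Part (iii) applies at each $p_k$ and at $p_\infty$, since these are limits of endpoints of periods. This proves (i).

\emph{Failure of $C^{1,1}$.} The $x_3$-component of $V_k$ lies in $[d_k/2,d_k]$. Since $s_k$ is real, its $x_2$-component equals
\[
2(-1)^k\kappa\,\Im\int_\R H^k\Theta^k\,dx .
\]
By Lemma~\ref{lem:displacement}, the slopes $m_k=x_2(V_k)/x_3(V_k)$ alternate in sign and satisfy $|m_k|\ge c\kappa\,d_k\log k$.

Consider a $C^1$ curve containing $K$. The chords from $p_k$ to $p_\infty$ are almost vertical, so near $p_\infty$ the curve is the graph of a function $f=(f_1,f_2)$ over the $x_3$-axis. For large $k$ the mean value theorem provides $z_k$ between $x_3(p_k)$ and $x_3(p_{k+1})$ with $f_2'(z_k)=m_k$. Then
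\[
|z_{k+1}-z_k|\le2d_k,\qquad|f_2'(z_{k+1})-f_2'(z_k)|\ge c\kappa\,d_k\log k .
\]
Since $\log(1/(2d_k))\le k$, this proves (ii), and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Let $\kappa>0$ be a small constant. After a rigid motion and a dilation we may assume that $p=0$ and that $\Gamma\cap B$ is the part in $B$ of the graph of a function $f\colon[-1,1]\to\C$, where $f(0)=f'(0)=0$ and $f'$ is $\kappa$-Lipschitz. We take $U=B$. Given a relatively closed set $K\subset\Gamma\cap B$, let $Y$ be the closure of $x_3(K)\cup\{\pm1\}$. We call the components of $[-1,1]\setminus Y$ \emph{gaps}.

For each $n$ choose points $-1=z_0<\dots<z_L=1$ in $Y$ which are $\frac1n$-dense in $Y$ and include the endpoints of all gaps longer than $\frac1n$. Each interval $(z_{j-1},z_j)$ is then a gap or has length at most $\frac3n$. Let $f_n$ be the piecewise cubic function which agrees with $f$ to first order at all $z_j$. The functions $f_n$ converge uniformly to a function $f_\infty$ with $f_\infty=f$ on $Y$. With $d_j=z_j-z_{j-1}$ we can write
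\[
f_n'(z_{j-1}+y)=f'(z_{j-1})+q_j(y)\qquad\text{for }0\le y\le d_j .
\]
Here $q_j$ is a quadratic polynomial with $q_j(0)=0$ and $|q_j'(y)|\le C\kappa(1+|y|/d_j)$ for all $y\in\C$.

Let $H^j$ be the profile with parameters $(d_j,M_j,M_j/2)$, where $M_j\ge M_0$ is the least integer satisfying \eqref{eq:parameters}. Thus a given gap receives the same profile for all large $n$. Let $y^j(\xi)=\int_{-\infty}^\xi H^j$. Integrating along $\R$ and then vertically shows that $|y^j|\le Cd_j$ on $G^j$. With $\mathcal H$ and $\mathcal G$ as in Corollary~\ref{cor:chain}, we define
\[
m(\xi)=f'(-1)+\sum_{j=1}^Lq_j\bigl(y^j(\xi-j\ell)\bigr),\qquad
\beta=\frac m{1+\sqrt{1+mm^*}},\qquad h=\frac{\mathcal H}{1-\beta\beta^*}.
\]

\emph{Admissibility.} Lemma~\ref{lem:profile}\,(i) gives $|H^j|\le3\Re H^j$ on $G^j$. Hence on $\mathcal G$ we have $|\mathcal H|\le3\Re\mathcal H$ as well as
\[
|m|+|\beta|\le C\kappa,\qquad|m'|+|\beta'|\le C\kappa\Re\mathcal H .
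\]
For small $\kappa$ it follows that
\[
\Re h\ge\tfrac12\Re\mathcal H,\qquad|h|\le2|\mathcal H|,\qquad|h'|\le\bigl(\tfrac\eta5+C\kappa^2\bigr)\Re\mathcal H,
\]
and that $|h|\ge\frac12|\mathcal H|$. So (A1) and (A2) hold by Corollary~\ref{cor:chain}. For $|s|\le v\le b(u)$ we have
\[
|\beta'_s|\le C\kappa\Re h_s\le C\kappa\,e^{\eta(v-s)}\Re h_v,\qquad|h_v|e^v\le1,
\]
which gives (A3).

\emph{The blow-up set.} By \eqref{eq:axis} we have $\gamma'=\mathcal H\,(m,1)$ on $\R$. We normalise $\gamma(\ell/2)=(f(-1),-1)$. As $\ell\to\infty$, the piece of the axis over the $j$-th period converges to the graph of $f_n$ over $[z_{j-1},z_j]$. In particular the axis passes within $C\kappa\le\eta$ of the origin, and its parts outside the $L$ periods avoid $B$.

We choose $\ell=\ell_n$ large, as in the previous proof. Then the axes converge in $B$ to the graph of $f_\infty$. Lemma~\ref{lem:blowup}\,(i) applies off this graph, and part (ii) applies at the points lying over gaps. The remaining points of the graph in $B$ are exactly those of $K$. Each of them is a limit of endpoints of periods, so part (iii) applies. Hence $K$ is the blow-up set.
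\end{proof}

\section{Conjectures}

We have not proved any upper bound on the modulus of continuity in Theorem~\ref{thm:main}, and White's $C^1$ theorem remains the best general statement. We conjecture that our example is sharp, in the sense that every blow-up set lies locally on a curve whose tangent has modulus of continuity $O(r\log\log(1/r))$. The reason is heuristic. A sheet which extends from distance $d$ to unit distance from the axis has conformal width about $\log(1/d)$. Only about $\log\log(1/d)$ dyadic ranges of frequencies can therefore contribute to an integral such as the one in Lemma~\ref{lem:displacement}, and embeddedness should limit each contribution to $O(d^2)$.

Theorem~\ref{thm:second} is local. We expect it to hold in a tubular neighbourhood of any compact $C^{1,1}$ arc. A complete description of blow-up sets would have to include all closed subsets of $C^{1,1}$ curves and the set of Theorem~\ref{thm:main}, while respecting Meeks' theorem along any arc that they contain.

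\end{document}
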